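\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}[section]
\newtheorem{cond}{Condition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\title{Rellich identities and sharp $L^p$ bounds for spectral clusters with Lipschitz coefficients and boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the $L^p$ norms of spectral clusters for an elliptic operator with Lipschitz coefficients, on a closed manifold or on a Lipschitz domain with the Dirichlet condition. In dimensions $n=2,3,4$ we prove Sogge's estimate for all $p\ge 2(n+2)/(n-1)$, endpoint included. This gives the sharp bound for every $p$, settles the conjecture of Koch, Smith and Tataru in these dimensions, and extends it to Lipschitz boundaries. For $n\ge5$ we prove Sogge's estimate for $p\ge4$. On closed manifolds we also obtain the conjectured exponent for every $p$, up to a factor $\lambda^\eps$. The starting point is the Rellich estimate for a whole spectral window used by Barnett and Hassell. We read it as an $L^1$ bound on the divergence of the stress tensor of the cluster, and test this bound against a vector field built from the stress tensor itself.
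\end{abstract}

\section{Introduction and main results}
\label{s:i}

How strongly a high-frequency eigenfunction can concentrate is a basic question of spectral geometry. The usual measure is the growth of $L^p$ norms, which also governs the convergence of eigenfunction expansions. On smooth closed manifolds the answer comes from a parametrix for the wave equation. When the medium or the boundary is only Lipschitz, rays can be bent or reflected so as to refocus many times, and no such parametrix is available.

We work under the following hypothesis.

\begin{cond}\label{c:a}
$M$ is a smooth closed manifold of dimension $n\ge2$, and $\Omega$ is either $M$ or an open subset with Lipschitz boundary. In local coordinates
\[
L=-b^{-1}\dv(a\nabla\,\cdot\,),
\]
where the real symmetric matrix $a$ and the density $b$ are positive and Lipschitz. The form domain of $L$ is $H^1_0(\Omega)$.
\end{cond}

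This includes the Dirichlet Laplacian on every bounded Lipschitz domain in $\R^n$. Write the eigenvalues of $L$ as $\lambda_j^2$. For $\lambda\ge1$ let $\Pi_\lambda$ project onto the eigenfunctions with $\lambda\le\lambda_j\le\lambda+1$. A function in its range is called a spectral cluster. Put
\[
\delta(p)=\frac{n-1}2-\frac np,\qquad
\sigma(p)=\max\Bigl\{\delta(p),\ \frac{2(n-1)}3\Bigl(\frac12-\frac1p\Bigr)\Bigr\},\qquad
p_n=\frac{2(n+2)}{n-1}.
\]
The two expressions in $\sigma(p)$ agree at $p=p_n$. The goal of this paper is to determine the growth of $\|\Pi_\lambda\|_{L^2\to L^p}$ under Condition~\ref{c:a}.

We first recall what is known. For smooth coefficients and $\Omega=M$, Sogge \cite{So} proved
\begin{equation}\label{e:sogge}
\|\Pi_\lambda\|_{L^2\to L^p}\le C\lambda^{\delta(p)}
\end{equation}
for $p\ge2(n+1)/(n-1)$. Smith and Sogge \cite{SS94} showed that for Lipschitz coefficients this can fail when $p<p_n$. Their examples lead to the conjecture, studied by Koch, Smith and Tataru \cite{KST08,KST14}, that for Lipschitz coefficients on a closed manifold
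\begin{equation}\label{e:conj}
\|\Pi_\lambda\|_{L^2\to L^p}\le C\lambda^{\sigma(p)},\qquad 2\le p\le\infty .
\end{equation}
Smith \cite{Sm} proved \eqref{e:conj} for $p\le2(n+1)/(n-1)$ and for $p=\infty$. The strongest results we know are those of \cite{KST14}. For $n=2$ they give \eqref{e:conj} for $p>8$, and with a logarithmic loss for $6<p\le8$. For $n\ge3$ they give it for $p>(6n-2)/(n-1)$. Orthonormal systems for nonsmooth metrics are treated in \cite{CNS}.

When there is a boundary and everything is smooth, Grieser \cite{Gr} proved \eqref{e:sogge} for $p=\infty$. Smith and Sogge \cite{SS07} proved it for $p\ge8$ if $n=2$, for $p\ge5$ if $n=3$, and for $p\ge4$ if $n\ge4$. Planar polygons are treated in \cite{BFM}. We know of no sharp result for general Lipschitz domains.

Our main result is the following.

\begin{theorem}\label{t:main}
Under Condition~\ref{c:a}, the estimate \eqref{e:sogge} holds for $\max(4,p_n)\le p\le\infty$. In particular, if $n=2,3,4$, then \eqref{e:conj} holds for all $2\le p\le\infty$.
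\end{theorem}

\begin{remark}
Since $p_2=8$, $p_3=5$ and $p_4=4$, the whole range in which \cite{SS07} proves \eqref{e:sogge} for smooth data survives when both the coefficients and the boundary are Lipschitz. The exponent $\sigma(p)$ cannot be lowered, even for the Laplacian on a convex domain (Section~\ref{s:ex}).
\end{remark}

For $n\ge5$ we have $p_n<4$. On closed manifolds we close this gap, up to an arbitrarily small loss.

\begin{theorem}\label{t:high}
Let $n\ge5$, and assume Condition~\ref{c:a} with $\Omega=M$. For every $\eps>0$,
\[
\|\Pi_\lambda\|_{L^2\to L^p}\le C_\eps\lambda^{\sigma(p)+\eps},\qquad 2\le p\le\infty .
\]
\end{theorem}

\begin{remark}
The double of a smooth Riemannian manifold with boundary carries a Lipschitz metric. Theorem~\ref{t:high} therefore applies to its Dirichlet and Neumann Laplacians. Up to $\lambda^\eps$ it gives \eqref{e:sogge} for $p\ge p_n$, which goes below the threshold $p=4$ of \cite{SS07}.
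\end{remark}

We now describe the ideas. In their work on eigenvalue inclusion, Barnett and Hassell \cite{BH} observed that the Rellich commutator argument \cite{HT} applies to a whole cluster $\varphi$ and gives $\|\partial_\nu\varphi\|^2_{L^2(\partial\Omega)}\le C\lambda^2\|\varphi\|^2$. The left side is twice the total force that the wall exerts on the wave. Their estimate thus says that the stress tensor $T$ of $\varphi$, extended by zero, has a divergence of mass $O(\lambda^2)$. A Lipschitz medium exerts a force of the same size, so the two kinds of roughness can be handled together (Lemma~\ref{l:rellich}).

This bound may be tested against any bounded vector field, including one that depends on $\varphi$. We use a convolution of $T$. The resulting quartic identity controls a Sobolev norm of the local average of $\varphi^2$ (Proposition~\ref{p:key}), and this is the norm needed at $p=p_n$. The identity is a stationary relative of the interaction Morawetz estimate \cite{CKSTT}, of the bilinear virial identities of Planchon and Vega \cite{PV}, who also control boundary terms by a Rellich argument, and of Serre's inequalities for divergence-free tensors \cite{Se}.

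For Theorem~\ref{t:high} we replace the quartic identity by a multilinear flux estimate, modelled on \cite{BCT} and on Guth's argument for Lipschitz tubes \cite{Gu}. We combine it with the Bourgain--Guth method \cite{BG} and with decoupling \cite{BD}.

Section~\ref{s:rel} proves the Rellich bound and Section~\ref{s:pair} the quartic estimate. The two theorems are proved in Sections~\ref{s:main} and~\ref{s:high}. Section~\ref{s:ex} gives examples, and Section~\ref{s:conc} lists what remains open.

\section{A Rellich bound for the stress tensor}
\label{s:rel}

Let $\varphi$ be a real cluster of norm one. Then $\|(L-\lambda^2)\varphi\|_2+\|\nabla\varphi\|_2\le C\lambda$. The same holds for $\chi\varphi$, where $\chi$ is a smooth cutoff to a small coordinate ball. After a linear change of variables, and multiplication of $a$ and $b$ by a constant, we may assume that $a=I$ and $b=1$ at the center. Extend the coefficients to $\R^n$, put $h=1/\lambda$, and set
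\[
u(x)=h^{(n-1)/2}(\chi\varphi)(hx).
\]
Keeping the names $a,b$ for the rescaled coefficients, we have
\begin{gather}
-\dv(a\nabla u)=bu+f\ \text{ in }\mathcal D,\qquad u\in H^1_0(\mathcal D),\qquad \operatorname{supp}u\subset\{|x|\le1/h\},\label{e:eq}\\
|a-I|+|b-1|\le\eps_0,\qquad |\nabla a|+|\nabla b|\lesssim h,\qquad h\|u\|_{H^1}^2+h^{-1}\|f\|_2^2\lesssim1 .\label{e:size}
\end{gather}
Here $\eps_0$ is as small as we wish, and $\mathcal D$ is $\R^n$ or a linear image of the region above a Lipschitz graph. Constants in $\lesssim$ and $O(\cdot)$ are independent of $h$ and $u$. We write $\la x\ra=(1+|x|^2)^{1/2}$.

Extend $u$ by zero and define
\[
\rho=u^2,\qquad G=a\nabla u\otimes a\nabla u,\qquad q=\tfrac12(a\nabla u\cdot\nabla u-b\rho),\qquad T=G-qa .
\]
The symmetric matrix $T$ is the stress tensor.

\begin{lemma}\label{l:rellich}
For every smooth vector field $Y$ we have $\bigl|\int T:\nabla Y\bigr|\lesssim\|Y\|_\infty$. That is, $\dv T$ is a measure of mass $O(1)$.
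\end{lemma}

\begin{proof}
We may assume that $Y$ has compact support and $|Y|\le1$. By the Lipschitz condition there is a constant vector $e$, with $|e|\lesssim1$, such that the forward flow $\Phi_s$ of either field $X=e\pm Y$ maps $\mathcal D$ into itself. Hence $u_s=u\circ\Phi_s^{-1}\in H^1_0(\mathcal D)$ for $s\ge0$.

The function $u$ minimizes $\mathcal J(v)=\int\frac12a\nabla v\cdot\nabla v-(bu+f)v$ over $H_0^1(\mathcal D)$. Changing variables and differentiating at $s=0$ gives
\begin{align*}
0\le\int &\tfrac12(\dv X)\,a\nabla u\cdot\nabla u-(a\nabla u)^j\,\partial_ku\,\partial_jX^k\\
&+\tfrac12(X\cdot\nabla a)\nabla u\cdot\nabla u+(bu+f)X\cdot\nabla u .
\end{align*}
By \eqref{e:size}, the terms containing $\nabla a$ and $f$ are $O(1)$, and $\int bu\,X\cdot\nabla u=-\frac12\int b\rho\dv X+O(1)$. Therefore $\pm\int(Ta^{-1})^{jk}\partial_jY^k\lesssim1$. This extends to Lipschitz $Y$ by approximation. Replacing $Y$ by $aY$ produces only a further error $h\|T\|_1\lesssim1$.
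\end{proof}

Testing \eqref{e:eq} against multiples of $u$ shows that $q=\frac14\dv(a\nabla\rho)+\frac12uf$ on all of $\R^n$. Consequently, if $|c|\lesssim1$ and $|\nabla c|\lesssim h$, then
\begin{equation}\label{e:q}
cq=\tfrac14\partial_k\partial_l(c\,a^{kl}\rho)+e_0+\dv e_1,\qquad \|e_0\|_1+\|e_1\|_1\lesssim1 .
\end{equation}

Our first use of Lemma~\ref{l:rellich} is a Morrey bound of the type found in \cite{PeV}.

\begin{lemma}\label{l:morrey}
Uniformly in $x_0\in\R^n$ and $r\ge1$,
\[
\int\frac{r^2}{(r^2+|x-x_0|^2)^{3/2}}\,(\rho+|\nabla u|^2)\,dx\lesssim1 .
\]
\end{lemma}

\begin{proof}
Take $x_0=0$, call the weight $\psi$, and let $Y=x(r^2+|x|^2)^{-1/2}$. Then $\nabla Y\ge\psi I$ and $|\nabla^3Y|+|\nabla^2\psi|\lesssim r^{-2}\psi$. By Lemma~\ref{l:rellich} and \eqref{e:q},
\[
\int\psi\tr G\le\int T:\nabla Y+\int q\,a:\nabla Y\lesssim1+r^{-2}\int\psi\rho .
\]
Since $b\rho=a\nabla u\cdot\nabla u-2q$, another use of \eqref{e:q} gives the same bound for $\int\psi\rho$. The last term is absorbed once $r$ exceeds a constant $r_0$. The range $1\le r\le r_0$ follows from $r=r_0$.
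\end{proof}

\section{Pairing the stress tensor with itself}
\label{s:pair}

Let $w_0\ge0$ be an even Schwartz function of integral one, with $w_0(0)>0$ and Fourier support in the unit ball. Put $w=\kappa^nw_0(\kappa\,\cdot)$, where $\kappa\le1$ is so small that $w>0$ on the closed unit ball. Write
\[
\bar g=g*w,\qquad \|g\|_*^2=\int|\xi|^{4-n}|\hat g(\xi)|^2\,d\xi .
\]
Lemma~\ref{l:morrey} shows that $\bar\rho$ and $\bar G$ are bounded.

\begin{proposition}\label{p:key}
If first $\kappa$ and then $\eps_0$ are chosen small enough, depending only on $n$, then $\|\bar\rho\|_*\lesssim1$.
\end{proposition}

In this section $C_n$ depends only on $n$, and $C_\kappa$ only on $n$ and $\kappa$. Put $\cR=\|\bar\rho\|_*$ and $\cG=\|\bar G\|_*$, both of which are finite. Define
\[
Q^{ij}=\tfrac14\partial_k\partial_l\,\overline{a^{ij}a^{kl}\rho},\qquad S=\bar G-Q .
\]
These are Schwartz functions with Fourier support in $|\xi|\le\kappa$. Lemma~\ref{l:rellich} and \eqref{e:q} give
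\begin{equation}\label{e:divS}
\|\dv S\|_1\lesssim1,\qquad\text{and hence}\qquad|\hat S(\xi)\xi|\lesssim1 .
\end{equation}

For a real symmetric Schwartz matrix field $A$, let
\[
X_A(x)=\int\frac{z\tr A(y)-A(y)z}{|z|^2}\,dy,\qquad z=x-y .
\]
The kernel $z/|z|^2=\nabla\log|z|$ has Fourier transform a positive multiple of $-i\xi|\xi|^{-n}$. Thus, for some $c_n>0$,
\begin{equation}\label{e:B}
\cB(A,A):=\operatorname{Re}\int\bigl(\hat A(\xi,\xi)\,\overline{\tr\hat A}-|\hat A\xi|^2\bigr)\frac{d\xi}{|\xi|^n}=c_n\int A:\nabla X_A .
\end{equation}
(In Fourier integrals a bar over a transform is complex conjugation.) We write $\cB(A,A')$ for the associated symmetric bilinear form.

If $n=2$, the integrand in the first expression is $\frac12(|\tr\hat A|^2-|\hat A|^2)$, so $\cB(A,A)$ is a positive multiple of $\int\det A$. If $n\ge3$, let $\omega=z/|z|$ and let $A^\perp$ be the compression of $A$ to $\omega^\perp$. Differentiating $X_A$ and symmetrizing in $x,y$ gives
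\begin{equation}\label{e:Bphys}
\cB(A,A)=c_n\iint\frac{\tr A^\perp(x)\tr A^\perp(y)-A^\perp(x):A^\perp(y)}{|x-y|^2}\,dx\,dy .
\end{equation}
In both cases $\cB(A,A)\ge0$ when $A\ge0$. In particular $\cB(\bar G,\bar G)\ge0$.

\begin{lemma}\label{l:X}
$\|X_S\|_\infty\lesssim1$. Consequently $|\cB(S,S)|\lesssim1$.
\end{lemma}

\begin{proof}
By translation it suffices to bound $X_S(0)$. Let $\omega=y/|y|$. For a unit vector $e$ put $e^\perp=e-(e\cdot\omega)\omega$. Then
\[
-e\cdot X_S(0)=\int\frac{(e\cdot\omega)\tr S^\perp-S(\omega,e^\perp)}{|y|}\,dy .
\]
Testing \eqref{e:divS} against the bounded fields $\omega$ and $(e\cdot\omega)\omega$ gives
\begin{equation}\label{e:two}
\int\frac{\tr S^\perp}{|y|}\,dy=O(1),\qquad
\int\frac{(e\cdot\omega)\tr S^\perp+S(\omega,e^\perp)}{|y|}\,dy=O(1).
\end{equation}
So it remains to bound $\int(e\cdot\omega)\tr S^\perp/|y|$.

Let $\Theta$ be homogeneous of degree $-1$ and smooth away from the origin. Then $\int\Theta\,Q=O(1)$. Indeed, $Q$ is bounded near the origin, and elsewhere two integrations by parts lead to $\int\la y\ra^{-3}\bar\rho$, which is bounded by Lemma~\ref{l:morrey}. We may therefore replace $S$ by $\bar G$, both in the remaining integral and in the first identity of \eqref{e:two}. Since $\tr\bar G^\perp\ge0$, that identity bounds the remaining integral.

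The last assertion follows from $\cB(S,S)=-c_n\int\dv S\cdot X_S$.
\end{proof}

The next two lemmas deal with the variable coefficients.

\begin{lemma}\label{l:mult}
If $|c|\le\gamma\lesssim1$ and $|\nabla c|\lesssim h$, then
\[
\|\overline{c\rho}\|_*\le C_n\gamma\cR+O(1),\qquad \|\overline{cG}\|_*\le C_n\gamma\cG+O(1).
\]
\end{lemma}

\begin{proof}
For $n\ge4$, the norm $\|\cdot\|_*$ is the $L^2$ norm or is given by a positive Riesz kernel. It then suffices to note that $|\overline{c\rho}|\le\gamma\bar\rho$ and $|\overline{cG^{ij}}|\le\gamma\tr\bar G$.

Let $n=2,3$, so that $\|\cdot\|_*$ is the $\dot H^s$ norm with $s=1$ or $s=\frac12$. Let $g$ be $\rho$ or an entry of $G$. Then
\[
\|\overline{cg}-c\bar g\|_{H^1}\lesssim h\|g\|_1\lesssim1 .
\]
The product rule for $s=1$, or the Gagliardo seminorm for $s=\frac12$, gives
\[
\|c\bar g\|_*\le C_n\gamma\|\bar g\|_*+O(h^s\|\bar g\|_2).
\]
Finally $\|\bar g\|_2^2\le\|\bar g\|_\infty\|\bar g\|_1\lesssim1/h$.
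\end{proof}

In particular,
\begin{equation}\label{e:Q}
\||\nabla|^{-2}Q\|_*\le C_n\cR+O(1),\qquad \|Q\|_*\le C_n\kappa^2\cR+O(1).
\end{equation}
Also $\tr G=b\rho+2q+(I-a^{-1}):G$. Hence \eqref{e:q}, \eqref{e:Q} and Lemma~\ref{l:mult} give
\begin{equation}\label{e:trace}
\|\tr\bar G-\bar\rho\|_*+\|\tr S-\bar\rho\|_*\le C_n(\eps_0+\kappa^2)\cR+C_n\eps_0\cG+O(1).
\end{equation}

\begin{lemma}\label{l:G}
If $\eps_0$ is small in terms of $\kappa$, then $\cG^2\le C_\kappa\bigl(\cB(\bar G,\bar G)+\cR^2\bigr)+O(1)$.
\end{lemma}

\begin{proof}
By \eqref{e:trace} it suffices to prove this with $C_\kappa\|\tr\bar G\|_*^2$ added on the right.

If $n\ge4$, use $|\bar G|\le\tr\bar G$. If $n=2$, use \eqref{e:divS}, \eqref{e:Q} and the inequality
\[
|\xi||\hat S|\le C\bigl(|\hat S\xi|+|\xi||\tr\hat S|\bigr),
\]
which holds for symmetric $2\times2$ matrices.

Let $n=3$. For $g$ with Fourier support in the unit ball, $\|g\|_*^2$ is comparable to $\iint|g(x)-g(y)|^2\la x-y\ra^{-4}$. For matrices $A,A'\ge0$,
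\[
|A-A'|^2\le(\tr A-\tr A')^2+2(\tr A\tr A'-A:A').
\]
Apply this to $\bar G(x)$ and $\bar G(y)$. The first term contributes $C\|\tr\bar G\|_*^2$. Put $Z(x,y)=(a\nabla u)(x)\times(a\nabla u)(y)$. Since $\la\cdot\ra^{-4}*w*w\le C_\kappa\la\cdot\ra^{-4}$, the second term contributes at most $C_\kappa\iint|Z|^2\la x-y\ra^{-4}$. On the other hand, \eqref{e:Bphys} reads
\[
\cB(\bar G,\bar G)=c_3\iiint\frac{(Z(x,y)\cdot z)^2}{|z|^4}\,(w*w)(x-y-z)\,dz\,dx\,dy .
\]
Restricting to $|z-(x-y)|\le1$ shows that the $z$-integral is at least $C_\kappa^{-1}|Z|^2\la x-y\ra^{-4}$.
\end{proof}

\emph{Proof of Proposition~\ref{p:key}.}
Expand
\[
\cB(\bar G,\bar G)=\cB(S,S)+2\cB(S,Q)+\cB(Q,Q).
\]
The first term is $O(1)$ by Lemma~\ref{l:X}. By \eqref{e:Q}, the last is at most $C_n\kappa^2\cR^2+O(1)$.

In the middle term, by \eqref{e:divS} and Cauchy--Schwarz, the parts that contain $\hat S\xi$ contribute
\[
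O\Bigl(\int_{|\xi|\le1}|\xi|^{1-n}|\hat Q|\,d\xi\Bigr)=O\bigl(\||\nabla|^{-2}Q\|_*\bigr)=O(\cR+1).
\]
What remains of $2\cB(S,Q)$ is $\operatorname{Re}\int\tr\hat S\;\overline{\hat Q(\xi,\xi)}\,|\xi|^{-n}d\xi$. By Lemma~\ref{l:mult}, $\hat Q(\xi,\xi)=-\frac14|\xi|^4\hat g$ for some $g$ with $\|g-\bar\rho\|_*\le C_n\eps_0\cR+O(1)$. By \eqref{e:trace}, this remaining part is therefore $-\frac14\cR^2$ plus small errors. Altogether,
\[
\cB(\bar G,\bar G)+\tfrac14\cR^2\le C_n(\eps_0+\kappa^2)\cR^2+C_n\eps_0\cG\cR+O(1+\cR+\cG).
\]
Fix $\kappa$ with $C_n\kappa^2\le\frac1{16}$. Insert Lemma~\ref{l:G} and take $\eps_0$ small. Since $\cB(\bar G,\bar G)\ge0$, we conclude that $\cB(\bar G,\bar G)+\cR^2\lesssim1$. \endproof

\section{Proof of Theorem~\ref{t:main}}
\label{s:main}

We first pass from local averages to the cluster itself.

\begin{lemma}\label{l:heat}
Let $2\le p\le\infty$ and $A\ge1$. If $\|\bar\rho\|_{p/2}\le A^2$ for all the localized clusters of Section~\ref{s:rel}, then $\|\Pi_\lambda\|_{L^2\to L^p}\lesssim A\lambda^{\delta(p)}$.
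\end{lemma}

\begin{proof}
Every cluster has the form $e^{-L/\lambda^2}\varphi$, where $\varphi$ is a cluster of comparable norm. We may assume that $\varphi$ is real. The Dirichlet heat kernel satisfies the Gaussian bound \cite{Da,SC}
\begin{equation}\label{e:gauss}
0\le e^{-L/\lambda^2}(x,y)\le C\lambda^ne^{-c\lambda^2\operatorname{dist}(x,y)^2}.
\end{equation}
Decompose $\varphi$ by a finite partition of unity and rescale each piece. Up to an exponentially small error outside the chart, the contribution of a piece is bounded by $Ce^{-c|\cdot|^2}*|u|$. Splitting the Gaussian over unit balls shows that this has $L^p$ norm $O(\|\bar\rho\|_{p/2}^{1/2})$. Undoing the scaling produces the factor $\lambda^{\delta(p)}$.
\end{proof}

\emph{Proof of Theorem~\ref{t:main}.}
Since $\bar\rho$ is bounded, it suffices to bound $\|\bar\rho\|_{p/2}$ for $p=\max(4,p_n)$. If $n\ge4$, then $\|\bar\rho\|_2\lesssim\|\bar\rho\|_*$, and Proposition~\ref{p:key} applies.

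For $n=2,3$ we use the argument of G\'erard, Meyer and Oru \cite{GMO}. Let $\zeta$ be a Schwartz function with $\hat\zeta=1$ on the unit ball, and put $\zeta_r=r^{-n}\zeta(\cdot/r)$. By Lemma~\ref{l:morrey}, $|\bar\rho*\zeta_r|\le C_0r^{1-n}$ for all $r>0$. Given $\alpha>0$, choose $r$ with $C_0r^{1-n}=\alpha/2$. Chebyshev's inequality for $\bar\rho-\bar\rho*\zeta_r$ gives
\[
|\{\bar\rho>\alpha\}|\lesssim\alpha^{-2}\int_{2C_0|\xi|^{n-1}\ge\alpha}|\widehat{\bar\rho}|^2\,d\xi .
\]
Multiply by $\alpha^{p_n/2-1}$ and integrate in $\alpha$. Since $(n-1)(p_n/2-2)=4-n>0$, we obtain
\[
\int\bar\rho^{\,p_n/2}\lesssim\|\bar\rho\|_*^2\lesssim1 .
\]
Lemma~\ref{l:heat} now gives \eqref{e:sogge}. For $n\le4$, interpolation with $p=2$ gives \eqref{e:conj}. \endproof

\section{Higher dimensions}
\label{s:high}

In this section $m=n-1\ge4$ and $p=p_n=2+6/m$. Points are written $(t,x)\in\R\times\R^m$, and $D=-i\partial$. We prove the estimate for a class of first-order equations that is preserved by rescaling, and then reduce to that class.

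\subsection{A model class}
Fix a large integer $N=N(n)$ and a small $\eta>0$. For $0<h\le1$, let $\cS(h)$ consist of the real continuous symbols $H(t,x,\xi)$, defined for $|\xi|\le2$, such that $\nabla_\xi H(0,0,0)=0$ and
\begin{gather}
|\nabla_xH(t,x,0)|\le h,\qquad |\nabla_{t,x}\partial_\xi^\alpha H|\le h\quad(1\le|\alpha|\le N),\label{e:S1}\\
|\partial_\xi^\alpha(H-\tfrac12|\xi|^2)|\le\eta\quad(2\le|\alpha|\le N).\label{e:S2}
\end{gather}
Let $P=D_t+H(t,x,D_x)$, with the coefficients on the left. It acts on functions $v(t,x)$ that are Schwartz in $x$ and have Fourier support in $|\xi|\le1$. Put $I=[0,1/h]$ and $B=\{|x|\le1/h\}$. For an interval $J\subset I$ with left endpoint $t_J$, put
\[
\cE_J(v)=\|v(t_J)\|_2+\int_J\|Pv\|_2\,dt,\qquad \cE=\cE_I .
\]
Let $\cC(h)$ be the best constant, over $H\in\cS(h)$, in
\[
\|v\|_{L^p(I\times B)}\le\cC(h)\,\cE(v).
\]

\begin{proposition}\label{p:model}
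For each $\eps>0$ there is $\eta>0$ such that $\cC(h)\lesssim h^{-\eps}$.
\end{proposition}

Taylor expansion at $\xi=0$ gives
\begin{equation}\label{e:taylor}
H(t,x,D)v=Vv+U\cdot Dv+\int\mathsf k(t,x,y)v(x-y)\,dy .
\end{equation}
Here $V$ and $U$ are real, $|\nabla_xV|+|\nabla_xU|\lesssim h$, and $|\mathsf k|+h^{-1}|\nabla_x\mathsf k|\lesssim\la y\ra^{-N}$. We record three consequences.

First, Schur's test shows that $H(t,x,D)$ is symmetric up to an error of norm $O(h)$. Hence $\sup_J\|v(t)\|_2\lesssim\cE_J(v)$. With Bernstein's inequality this gives $\cC(h)\lesssim h^{-1/p}$.

Second, let $\psi$ be a Schwartz function with Fourier support in the unit ball and $|\psi|\ge1$ on the unit ball. If $h\le\frac12$ and $v$ has Fourier support in $|\xi|\le\frac12$, then, because $|U|\lesssim\la hx\ra$ for $t\in I$,
\begin{equation}\label{e:spat}
\|[P,\psi(hx)]v\|_2\lesssim h\|\la hx\ra^{-n}v\|_2 .
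\end{equation}

Third, let $K$ be a large integer. Take a partition of unity $\chi_\nu=\chi(K(\xi-\xi_\nu))$, where $\chi$ is supported in $|\xi|\le\frac12$ and the $\xi_\nu$ form a lattice of spacing comparable to $1/K$. Put $v_\nu=\chi_\nu(D)v$. If $c(x)$ is a Lipschitz function, Bessel's inequality over the lattice gives
\[
\sum_\nu|[c,\chi_\nu(D)]v(x)|^2\lesssim\|\nabla c\|_\infty^2K^{-m}\int|y|^2\la y/K\ra^{-2n}|v(x-y)|^2dy .
\]
Apply this to each term of \eqref{e:taylor}. We find $\sum_\nu\|[P,\chi_\nu(D)]v\|_2^2\lesssim K^2h^2\|v\|_2^2$. Therefore
\begin{equation}\label{e:caps}
\sum_\nu\cE_J(v_\nu)^2\lesssim\cE(v)^2\qquad\text{whenever }|J|\le1/(Kh).
\end{equation}
In the rest of the proof of Proposition~\ref{p:model}, dependence of constants on $K$ is always indicated, and $h$ is small in terms of all the other parameters.

\begin{lemma}\label{l:rescale}
There is an integer $C_1=C_1(n)$ such that, if $|J|=1/(C_1Kh)$, then
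\[
\|v_\nu\|_{L^p(J\times2B)}\lesssim K^{-1/p}\,\cC(C_1K^3h)\,\cE_J(v_\nu).
\]
\end{lemma}

\begin{proof}
Put $\tilde h=C_1K^3h$ and $r=K/\tilde h$. Take the points $x_j$ of a lattice of spacing a small multiple of $r$, with $|x_j|\lesssim1/h$. Let $c_j=\nabla_\xi H(t_J,x_j,\xi_\nu)$, which is $O(1)$. For $t\in J$, the map $x\mapsto(t-t_J)\nabla_\xi H(t_J,x,\xi_\nu)$ has Lipschitz constant at most $\frac12$. So the points $x_j+c_j(t-t_J)$ are $r$-dense in $2B$, and are separated by a fixed multiple of $r$.

Set $t=t_J+K^2s$ and $x=x_j+c_jK^2s+Ky$, and write $v_\nu=e^{i\xi_\nu\cdot x}\tilde v_j(s,y)$. In these variables $K^2P$ becomes $D_s+\tilde H(s,y,D_y)$, where
\[
\tilde H(s,y,\zeta)=K^2\bigl(H(t,x,\xi_\nu+\zeta/K)-c_j\cdot\zeta/K\bigr).
\]
The chain rule shows that $\tilde H\in\cS(\tilde h)$ if $C_1$ is large.

Apply the definition of $\cC(\tilde h)$ to $\psi(\tilde hy)\tilde v_j$. By \eqref{e:spat} and the separation of the centers, the corresponding norms $\tilde\cE_j$ satisfy $\sum_j\tilde\cE_j^2\lesssim K^{-m}\cE_J(v_\nu)^2$. The Jacobian is $K^{m+2}$ and $p\ge2$. Summing over $j$ thus gives the claim with the factor $K^{(m+2)/p-m/2}$. This equals $K^{-1/p}$, because $m/2=(m+3)/p$.
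\end{proof}

\subsection{A multilinear flux estimate}
Let $k=\lceil m/3\rceil+1$. Then $3\le k\le n$ and
\begin{equation}\label{e:k}
\frac{2k}{k-1}\le p\le\frac{2k}{k-2}.
\end{equation}
Call $\nu_1,\dots,\nu_k$ \emph{transverse} if $|(\xi_{\nu_2}-\xi_{\nu_1})\wedge\dots\wedge(\xi_{\nu_k}-\xi_{\nu_1})|\ge K^{1-k}$. For $z=(t_0,x_0)$ put
\[
\mu_\nu(z)=\int\la x-x_0\ra^{-2n}|v_\nu(t_0,x)|^2\,dx .
\]

\begin{lemma}\label{l:multi}
If $\eta$ is small in terms of $K$, then for every transverse $k$-tuple and every $\eps>0$,
\[
\Bigl\|\prod_{i=1}^k\mu_{\nu_i}^{1/(2k)}\Bigr\|_{L^p(I\times B)}\le C_{K,\eps}\,h^{-\eps}\,\cE(v).
\]
\end{lemma}

\begin{proof}
Normalize $\cE(v)=1$. Then $\mu_\nu\lesssim1$, so by \eqref{e:k} it suffices to show that $\int\prod_i\mu_{\nu_i}^{1/(k-1)}\le C_{K,\eps}h^{-\eps}$.

Let $\theta>0$ be small, to be chosen in terms of $K$ and $\eps$. At the cost of a constant depending on $\theta$, we make two reductions. We replace $v_{\nu_i}$ by a piece $v_i$ with Fourier support in a ball $|\xi-\xi_i|\le\theta$. We also restrict the integral to a cube of side $\theta/h$, with center $z_*$. Put $f_i=Pv_i$ and $c_i=\nabla_\xi H(z_*,\xi_i)$. For small $\eta$, the wedge product of the vectors $(1,c_i)$ has norm at least $c_K>0$.

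Let $r\ge1/\theta$. Let $x(t)$ be a line of velocity $c_i$ that meets the cube, and put $\phi=\la(x-x(t))/r\ra^{-2n}$. We claim that, during the time interval of the cube,
\begin{equation}\label{e:flux}
\Bigl|\frac d{dt}\int\phi|v_i|^2\Bigr|\lesssim\Bigl(\frac\theta r+h\Bigr)\int\phi|v_i|^2+\int\phi|f_i||v_i|,
\end{equation}
with a constant independent of $\theta$.

To see this, modulate $v_i$ and expand as in \eqref{e:taylor}, but around $\xi_i$. The potential drops out. The drift satisfies $|U-c_i|\lesssim\theta+h|x-x(t)|$ and $\dv U=O(h)$, which gives the stated bound for its contribution. The remaining symbol is real and vanishes to second order at $\xi_i$. After a cutoff at scale $\theta$, its kernel satisfies $|\mathsf k|+h^{-1}|\nabla_x\mathsf k|\lesssim\theta^{m+2}\la\theta y\ra^{-N}$. Its contribution is the quadratic form with kernel
\[
\phi(x)\mathsf k(t,x,x-y)-\phi(y)\mathsf k(t,y,x-y).
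\]
Schur's test bounds this form by $C(\theta/r+h)\int\phi|v_i|^2$, proving \eqref{e:flux}.

For a subcube $\Lambda$ of side $R$, with time interval $I_\Lambda$ and spatial center $x_\Lambda$, put $\phi_\Lambda=\la(x-x_\Lambda)/R\ra^{-2n}$ and
\[
E_i(\Lambda)=\sup_{t\in I_\Lambda}\int\phi_\Lambda|v_i|^2dx+\int_{I_\Lambda}\!\int\phi_\Lambda|f_i||v_i|\,dx\,dt .
\]
Suppose $r=\theta R\ge1/\theta$, and divide $\Lambda$ into cubes $\Lambda'$ of side $r$. Cover $\Lambda$ by boundedly overlapping tubes $\cT$ of width $r$ and direction $(1,c_i)$. Let $\phi_\cT$ be the weight $\phi$ along the axis of $\cT$, and let $t_\Lambda$ be the initial time of $\Lambda$. Set
\[
F_i(\cT)=\int\phi_\cT|v_i|^2dx\Big|_{t=t_\Lambda}+\int_{I_\Lambda}\!\int\phi_\cT|f_i||v_i|\,dx\,dt .
\]
Since $(\theta/r+h)R\lesssim1$, Gronwall's inequality and \eqref{e:flux} give $E_i(\Lambda')\lesssim F_i(\cT)$ whenever $\Lambda'$ meets $\cT$. Moreover $\sum_\cT\phi_\cT\lesssim\phi_\Lambda$, so $\sum_\cT F_i(\cT)\lesssim E_i(\Lambda)$.

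Apply the Loomis--Whitney inequality in each $k$-plane parallel to the vectors $(1,c_i)$. Sum over these planes, using H\"older's inequality and $k/(k-1)\ge1$. The result is
\[
\sum_{\Lambda'\subset\Lambda}\prod_iE_i(\Lambda')^{1/(k-1)}\le C_K\prod_iE_i(\Lambda)^{1/(k-1)},
\]
where $C_K$ does not depend on $\theta$. Choose $\theta$ to be the reciprocal of an integer, with $C_K\le\theta^{-\eps}$. Iterate from side $\theta/h$ down to a side between $\theta^{-1}$ and $\theta^{-2}$. The accumulated constant is at most $h^{-\eps}$. At the top scale $E_i\le C_\theta$, and at the bottom scale $E_i(\Lambda')$ dominates the local mass of $v_i$ throughout $\Lambda'$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:model}}
We use the following theorem of Bourgain and Demeter \cite{BD}. Let $F_\nu$ be functions on $\R^{1+j}$ with Fourier supports in
\[
\{|\xi-\xi_\nu|\le CK^{-1},\ |\tau+\tfrac12|\xi|^2|\le CK^{-2}\},
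\]
where the balls around the $\xi_\nu$ lie in a fixed bounded set and overlap boundedly. If $2\le p\le2(j+2)/j$, then
\[
\Bigl\|\sum_\nu F_\nu\Bigr\|_p\le C_\eps K^\eps\Bigl(\sum_\nu\|F_\nu\|_p^2\Bigr)^{1/2}.
\]
By \eqref{e:k} this applies with $j=k-2$.

Take $\eta\le K^{-2}$, and let $J$ be as in Lemma~\ref{l:rescale}. Fix $z=(t_0,x_0)\in J\times B$, and let $\Box$ be the ball of radius $K^2$ around $z$. Freeze the symbol and solve the frozen equation:
\[
H_0(\xi)=H(z,\xi)-H(z,0),\qquad F_\nu(t)=e^{-i(t-t_0)H_0(D)}v_\nu(t_0).
\]
Multiplying $v$ by $\exp\bigl(i\int_{t_0}^tH(s,x_0,0)\,ds\bigr)$ replaces the symbol by $H_0+O(h|(t,x)-z|)$. So Duhamel's formula gives $|v|\le|\sum_\nu F_\nu|+C_Ke(z)$ on the part of $\Box$ with $t\in J$, where
\[
e(z)=\int_{t\in J,\ |t-t_0|\le K^2}\bigl\|\la x-x_0\ra^{-n}(|Pv|+h|v|)\bigr\|_2\,dt .
\]
Minkowski's inequality gives $\|e\|_{L^p(J\times B)}\le C_K\cE(v)$.

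Let $\Psi$ be a Schwartz function adapted to $\Box$, with $|\Psi|\ge1$ on $\Box$ and Fourier support in the ball of radius $K^{-2}$. Put
\[
\beta_\nu(z)^p=K^{-2m}\int\la(x-x_0)/K^2\ra^{-pn}|v_\nu(t_0,x)|^p\,dx .
\]
On the frequency support of $v_\nu$, the kernel of $e^{-isH_0(D)}$ is
\[
O\bigl(\la s/K^2\ra^NK^{-m}\la(x-s\nabla H_0(\xi_\nu))/K\ra^{-N}\bigr).
\]
Hence $K^{-2n/p}\|\Psi F_\nu\|_p\lesssim\beta_\nu$. Bernstein's inequality gives $\beta_\nu\le C_K\mu_\nu^{1/2}$.

Call $\nu$ significant if $\beta_\nu\ge K^{-m}\max\beta$. The other indices contribute $O(\max\beta)$ in total. There are now two cases.

If some significant $k$-tuple is transverse, then $\sum_\nu\beta_\nu\le C_K\prod_i\beta_{\nu_i}^{1/k}$.

Otherwise, a greedy choice shows that all significant $\xi_\nu$ lie within $1/K$ of an affine plane of dimension $k-2$. After an affine change of frequency variables, this plane is $\{\xi''=0\}$, where $\xi=(\xi',\xi'')$. The functions $\Psi F_\nu$ then have Fourier support in $|\tau+\frac12|\xi'|^2|\lesssim K^{-2}$. Apply decoupling for each fixed $x''$, and then Minkowski's inequality.

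In either case,
\begin{align*}
K^{-2n/p}\|v\|_{L^p(\Box\cap\{t\in J\})}\le{}&C_\eps K^\eps\Bigl(\sum_\nu\beta_\nu(z)^2\Bigr)^{1/2}\\
&+C_K\sum_{\rm transverse}\prod_i\mu_{\nu_i}(z)^{1/(2k)}+C_Ke(z).
\end{align*}
Take the $L^p$ norm in $z\in J\times B$. The left side then dominates $\|v\|_{L^p(J\times B)}$. On the right,
\[
\|\beta_\nu\|_{L^p(J\times B)}\lesssim\|v_\nu\|_{L^p(J\times2B)}+C_K\cE(v).
\]
Minkowski's inequality, \eqref{e:caps} and Lemmas~\ref{l:rescale} and~\ref{l:multi} give
\[
\|v\|_{L^p(J\times B)}\le\bigl(C_\eps K^{\eps-1/p}\cC(C_1K^3h)+C_{K,\eps}h^{-\eps}\bigr)\cE(v).
\]
Sum the $p$th powers over the $C_1K$ intervals $J$ that make up $I$. We obtain
\[
\cC(h)\le C_\eps K^\eps\,\cC(C_1K^3h)+C_{K,\eps}h^{-\eps}.
\]
Choose $K$ so that $C_\eps K^\eps\le\frac12(C_1K^3)^\eps$, and then choose $\eta$. Iteration shows that $h^\eps\cC(h)$ is bounded. \endproof

\subsection{Proof of Theorem~\ref{t:high}}
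By interpolation with $p=2$ and $p=\infty$, it suffices to treat $p=p_n$. Fix $\eps$, and take $\eta$ from Proposition~\ref{p:model}. Let $u$ satisfy \eqref{e:eq}--\eqref{e:size} with $\mathcal D=\R^n$. Put $\mathcal L=-\dv(a\nabla\,\cdot\,)-b$.

If $\chi\in C_c^\infty(\R^n)$, then $[\chi(D),a]$ maps $L^2$ to $H^1$ with norm $O(h)$, by Schur's test. Hence $\|\mathcal L\chi(D)u\|_2\lesssim h^{1/2}$.

Take $\theta$ small in terms of $\eta$, and then $\eps_0$ small in terms of $\theta$. By smooth Fourier multipliers, split $u$ into $u_-$, $u_+$ and finitely many pieces $v$. The function $u_-$ has frequencies of modulus at most $1-\theta/8$, and $u_+$ has frequencies of modulus at least $1+\theta/8$. Each $v$ has frequencies within $\theta$ of a point of the unit sphere.

The form of $\mathcal L$ is definite on each of the first two frequency ranges, so $\|u_\pm\|_2\lesssim h^{1/2}$. These pieces contribute $O(1)$ to $\|\bar\rho\|_{p/2}$.

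For a piece $v$, rotate so that its frequencies are near $(\tau,\xi)=(1,0)$. There the principal symbol of $\mathcal L$ factors as a nonvanishing symbol times $\tau+H(t,x,\xi)$. Here
\[
H=-\sqrt{1-|\xi|^2}+O(\eps_0),
\]
together with its $\xi$-derivatives, and $H$ satisfies \eqref{e:S1} with $Ch$ in place of $h$. Apply the operator whose symbol is the reciprocal of the first factor, cut off in frequency. Moving Lipschitz coefficients through its kernel costs $O(h)$, so
\[
\|(D_t+H(t,x,D_x))v\|_2\lesssim h^{1/2}.
\]
Together with $\|v\|_2\lesssim h^{-1/2}$ and the energy inequality, this gives $\cE_J(v)\lesssim1$ on every interval of length $O(1/h)$.

Now rescale as in the proof of Lemma~\ref{l:rescale}, with $K=1/(2\theta)$ and $\xi_\nu=0$. For small $\theta$ and $\eps_0$, the rescaled symbols satisfy \eqref{e:S2}. Proposition~\ref{p:model}, summed over $O(1)$ time intervals, gives $\|v\|_p\lesssim h^{-\eps}$ on the ball of radius $2/h$. Outside that ball $v$ is $O(h^\infty)$ in $L^p$. Thus $\|\bar\rho\|_{p/2}\lesssim h^{-2\eps}$, and Lemma~\ref{l:heat} completes the proof. \endproof

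\section{Examples}
\label{s:ex}

Both exponents in $\sigma(p)$ are necessary. The arguments are standard, and the second is a version of the whispering gallery modes of the disk.

By \eqref{e:gauss}, $\|\Pi_\lambda\|_{L^2\to L^\infty}\lesssim\lambda^{n/p}\|\Pi_\lambda\|_{L^2\to L^p}$. The square of the left side is at least a constant times the rank of $\Pi_\lambda$. By Weyl's law, this rank exceeds $c\lambda^{n-1}$ along a sequence $\lambda\to\infty$. So $\delta(p)$ cannot be lowered on any domain.

Next take the Dirichlet Laplacian on the convex domain
\[
\Omega=\{(y,z)\in\R^2\times\R^{n-2}:\ |y|+|z|<1\}.
\]
Let $\varphi$ be a normalized lowest eigenfunction among functions of angular momentum $\ell$ in $y$, and let $\lambda^2$ be its eigenvalue. A trial function supported at distance about $\ell^{-2/3}$ from the rim $\{|y|=1\}$ gives $\ell^2\le\lambda^2\le\ell^2+C\ell^{4/3}$. Therefore
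\[
\int(|y|^{-2}-1)|\varphi|^2\le C\ell^{-2/3}.
\]
So half of the mass lies in $\{1-|y|\le C'\ell^{-2/3}\}$, a set of volume $O(\ell^{-2(n-1)/3})$. H\"older's inequality then gives
\[
\|\varphi\|_p\ge c\lambda^{\frac{2(n-1)}3(\frac12-\frac1p)}.
\]
Examples on closed manifolds with Lipschitz coefficients are given in \cite{SS94}.

\section{Conclusions}
\label{s:conc}

In dimensions two, three and four we have found the sharp $L^p$ bound for spectral clusters, for every $p$, when the coefficients and the boundary are Lipschitz. The boundary enters only through the Rellich bound for a spectral window and the Gaussian bound for the heat kernel. On closed manifolds, the exponent in \eqref{e:conj} is now determined in every dimension.

For $n\ge5$ our results fall short of \eqref{e:conj} in two ways. Theorem~\ref{t:high} loses $\lambda^\eps$, a loss that Theorem~\ref{t:main} removes only for $p\ge4$. Theorem~\ref{t:high} also does not allow a Lipschitz boundary, because its frequency cutoffs do not respect the boundary condition. The Neumann problem on Lipschitz domains is not covered by either theorem.

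\end{document}
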